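\documentclass[12pt]{amsart}
\usepackage[hmarginratio={1:1}]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Db{\mathbb{D}}
\newcommand\Hb{\mathbb{H}}
\newcommand\M{\mathcal{M}}
\newcommand\dv{\mathrm{d}}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\set[1]{\{#1\}}
\newcommand\defword[1]{\underline{\smash{#1}}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{propn}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\title[Exotic Stein structures]{Exotic Stein structures on Koras--Russell threefolds and their suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a criterion for an affine variety with a hyperbolic $\C^*$-action to contain a non-displaceable immersed Lagrangian. We use it to prove a conjecture of Auroux, Bai and Pomerleano: the threefold $x+y(x^2+z^3)+t^2=0$ and its suspension are symplectically exotic, and so are not biholomorphic to $\C^3$ and $\C^5$. The criterion also applies to infinite families of Koras--Russell threefolds, including ones of the third kind, and to all their iterated suspensions.
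\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Our aim is to distinguish certain contractible affine varieties from $\C^n$ as complex manifolds, using Lagrangians swept out by a circle action. The motivating examples are
\[
  H'=\set{x+y(x^2+z^3)+t^2=0}\subset\C^4,\qquad
  M'=\set{uv=x+y(x^2+z^3)+t^2}\subset\C^6,
\]
which are diffeomorphic to $\R^6$ and $\R^{10}$. On the basis of mirror symmetry, Auroux, Bai and Pomerleano conjectured that both contain compact, Floer-theoretically essential immersed Lagrangians \cite[Conjecture~1.5]{ABP}. We confirm this:

\begin{thm}[see Corollary~\ref{cor:conj}]\label{thm:intro-conj}
  For suitable Stein potentials, $H'$ and $M'$ each contain a closed immersed Lagrangian which has non-zero Floer cohomology and is not Hamiltonian displaceable. In particular, $H'$ is not biholomorphic to $\C^3$, and $M'$ is not biholomorphic to $\C^5$.
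\end{thm}

Both cases belong to a single family. Given integers $k,d,l,m\ge1$ with $dl\ge2$, and $a,b_1,\dots,b_k\ge2$, consider the smooth hypersurface
\begin{equation}\label{eq:family}
  X=\set{x+y^m(x^d+z^a)^l+t_1^{b_1}+\dots+t_k^{b_k}=0}\subset\C^{k+3}.
\end{equation}

\begin{thm}[see Theorem~\ref{thm:exotic}]\label{thm:intro-family}
  If $m\ge l$, then $X$ is not symplectomorphic to the standard $\R^{2k+4}$. Moreover, $X$ is not biholomorphic to $Y\times\C$ for any complex manifold $Y$.
\end{thm}

We first say where these varieties come from. In their work on the linearization of $\C^*$-actions on $\C^3$, Koras and Russell \cite{KR} constructed a collection of smooth contractible affine threefolds with hyperbolic $\C^*$-actions, all diffeomorphic to $\R^6$. Kaliman and Makar-Limanov \cite{KML} showed that the non-trivial ones are not algebraically isomorphic to $\C^3$, which leaves the question of whether they are biholomorphic to it.

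The variety \eqref{eq:family} is a Koras--Russell threefold when $k=1$, $a$ is prime to $b_1d$, and $m$ is prime to $ab_1(dl-1)$. For $m=1$, it is of the \emph{first kind} if $d=1$ (substitute $x-z^a$ for $x$), and of the \emph{second kind} if $d\ge2$. For $m\ge2$ it falls among the remaining ones, said to be of the \emph{third kind}. The \emph{suspension} of a hypersurface $\set{g=0}$ is the hypersurface $\set{uv=g}$; it is contractible when $\set{g=0}$ is smooth and contractible \cite{KZ}. Suspending \eqref{eq:family} amounts to appending two exponents $b_j=2$, so the family is closed under this operation.

The strategy of detecting an exotic Stein structure by a Lagrangian that cannot be displaced is due to Seidel and Smith \cite{SS}, who applied it to powers of Ramanujam's surface. McLean produced further examples using symplectic homology \cite{McL09}, and showed that an affine variety symplectomorphic to $\C^n$ is uniruled by affine lines \cite{McL14}. The latter result handles those members of \eqref{eq:family} which are not uniruled, but it says nothing about $H'$ or $M'$, both of which contain Zariski-open cylinders. In the other direction, according to Casals and Murphy \cite{CM}, the Russell cubic ($k=m=d=1$, $l=2$, $\set{a,b_1}=\set{2,3}$) is Stein deformation equivalent to $\C^3$. We do not settle any of the cases with $m<l$; see Remark~\ref{rmk:borderline}.

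The work closest to ours is \cite{ABP}, where the suspension of a tom Dieck--Petrie surface is shown not to be biholomorphic to $\C^4$. There, one constructs an immersed $S^2\times T^2$, classifies its holomorphic discs of Maslov index two, and shows that their contributions cancel. We follow \cite{ABP} in using immersed Lagrangians and in adapting the potential to the Lagrangian, but we do not count any discs.

Here is the idea. The function $y$ has negative weight for the $\C^*$-action on $X$, and the other coordinates have positive weights. We take an exact Lagrangian $S$ in the slice $\set{y=1}$ and sweep it around by the circle action. The result is immersed, and the only discs which could allow it to be displaced are those with at most one corner. Such a disc has to meet the divisor $\set{y=0}$. On the other hand, there is an invariant monomial $z^Ny^w$ which vanishes to order at least $w$ along this divisor. If the argument of $z$ varies little enough on $S$, then this monomial cannot wind $w$ times along the boundary of the disc, and so no such disc exists.

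In \S\ref{sec:preparations} we collect what we need about discs and potentials, in \S\ref{sec:criterion} we turn the above into a general criterion, and in \S\ref{sec:exotic} we construct $S$.

\subsection{Recollections on Stein manifolds}\label{subsec:stein}
Let $(X,J)$ be a Stein manifold. By a \defword{potential} we mean a smooth, exhausting, strictly plurisubharmonic function $\Phi\colon X\to\R$. It determines forms $\lambda_\Phi=-\dv\Phi\circ J$ and $\omega_\Phi=\dv\lambda_\Phi$, and a K\"ahler metric $\omega_\Phi(\cdot,J\cdot)$. We call $\Phi$ \defword{complete} if its gradient with respect to this metric is a complete vector field.

\begin{thm}[{\cite[1.4.A]{EG}; see also \cite[Propositions~11.8 and~11.22]{CE}}]\label{thm:EG}
  If $\Phi$ and $\Psi$ are complete potentials on the same Stein manifold $X$, then $(X,\omega_\Phi)$ and $(X,\omega_\Psi)$ are symplectomorphic.
\end{thm}

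The symplectic structure referred to in Theorem~\ref{thm:intro-family} is the one given by any complete potential.

A potential $\Phi$ can be made complete without changing it on a given sublevel set $\set{\Phi\le c}$. To see this, take an increasing convex function $\kappa$ with $\kappa(s)=s$ for $s\le c$ and $\kappa(s)=Ae^s+A'$ for large $s$, and put $\Psi=\kappa\circ\Phi$. The metric of $\Psi$ is at least $\kappa''(\Phi)\,\dv\Phi^2$. Outside a compact set, we therefore have $\abs{\dv\Psi}^2\le(\kappa')^2/\kappa''=\Psi-A'$, so $\Psi$ grows at most exponentially along its gradient lines.

\subsection{Preliminaries and notation}
We write $\Db$ for the closed unit disc and $\Hb$ for the closed upper half-plane. Closed manifolds are assumed non-empty.

\subsubsection{Lagrangians}
A Lagrangian immersion $\iota\colon L\to(X,\omega_\Phi)$ is \defword{exact} if $\iota^*\lambda_\Phi$ is exact. A complex submanifold of $\C^M$ carries the restriction of the potential $\abs{\,\cdot\,}^2$ unless we specify another.

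\subsubsection{Displaceability}
A compact subset $K$ of a symplectic manifold is \defword{displaceable} if it is disjoint from its image under the time-one map of some compactly supported, time-dependent Hamiltonian.

\begin{lem}\label{lem:split}
  If a Stein manifold $X$ is biholomorphic to $Y\times\C$, then for any complete potential, every compact subset of $X$ is displaceable.
\end{lem}
\begin{proof}
  The manifold $Y$ is Stein, being a closed submanifold of $X$. Let $\Phi_Y$ be a complete potential on it. By Theorem~\ref{thm:EG}, we may use the complete potential $\Phi_Y+\abs{\zeta}^2$, where $\zeta$ is the coordinate on $\C$. A long translation in $\zeta$ is Hamiltonian and displaces a given compact set, and its Hamiltonian can be cut off away from the region swept out by that set.
\end{proof}

\section{Preparations for the criterion}\label{sec:preparations}
\subsection{Teardrops}
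In this subsection, $X$ is a closed complex submanifold of some $\C^M$, $\Phi$ is any potential on $X$, and $\iota\colon L\to(X,\omega_\Phi)$ is a Lagrangian immersion of a closed manifold. We assume nothing about its self-intersections.

\begin{defn}\label{defn:teardrop}
  A \defword{teardrop} on $\iota$ is a non-constant holomorphic map $v\colon\Hb\to X$ with relatively compact image and $\int v^*\omega_\Phi<\infty$, together with a continuous map $\ell\colon\R\to L$ such that $v|_\R=\iota\circ\ell$.
\end{defn}

Thus the boundary of a teardrop may pass from one sheet of $\iota(L)$ to another only at $\infty$. In particular, a non-constant holomorphic disc with no corners, or with one, gives a teardrop.

The following is Gromov's argument \cite{Gro}, in the form given to it by Oh \cite{Oh}. Versions for immersed Lagrangians appear in \cite{IS,Aka}. We include a proof, since it matters to us that no further corners occur.

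\begin{propn}\label{propn:gromov}
  If $\iota(L)$ is displaceable, then there is a teardrop on $\iota$.
\end{propn}
\begin{proof}
  Let $H\colon[0,1]\times X\to\R$ be a compactly supported Hamiltonian whose time-one map displaces $\iota(L)$. Define $V_H$ by $\omega_\Phi(V_H,\cdot)=-\dv H$, and set $\lVert H\rVert=\int_0^1(\max H_\tau-\min H_\tau)\,\dv\tau$.

  Choose functions $\beta_R\colon\R\to[0,1]$ for $R\ge0$, depending smoothly on $R$, as follows. Each $\beta_R$ is supported in $[-R-1,R+1]$, is non-decreasing on $(-\infty,0]$ and is non-increasing on $[0,\infty)$. Moreover $\beta_0=0$, and $\beta_R=1$ on $[-R,R]$ when $R\ge1$. Identify $\Db\setminus\set{\pm1}$ conformally with the strip $\R\times[0,1]\ni(s,\tau)$, and fix $q\in L$.

  Consider pairs $(u,\ell)$, where $u\in W^{1,4}(\Db,X)$ and $\ell\colon\partial\Db\to L$ is a continuous map with $\iota\circ\ell=u|_{\partial\Db}$ and $\ell(1)=q$. We keep only those pairs which are homotopic, through such pairs, to the constant one. Let $\M_R$ be the set of these which satisfy
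  \begin{equation}\label{eq:floer}
    \partial_su+J\big(\partial_\tau u-\beta_R(s)V_H(\tau,u)\big)=0.
  \end{equation}
  Near each point of $\partial\Db$, the lift $\ell$ singles out one embedded sheet of $\iota(L)$. The local theory is therefore that of an embedded Lagrangian boundary condition (see \cite[Appendices~B and~C]{MS}). In particular, \eqref{eq:floer} defines a family of Fredholm sections. The index is $0$, since the Maslov index vanishes and we have fixed $\ell(1)$.

  We have two uniform bounds. First, all solutions lie in a compact sublevel set $K$ of $\Phi$ containing $\iota(L)$ and the support of $H$, because $\Phi\circ u$ is subharmonic wherever $u$ lies outside $K$. Second, $\int u^*\omega_\Phi=0$ by the homotopy condition, and so
  \begin{equation}\label{eq:energy}
    \iint\abs{\partial_su}^2\,\dv s\,\dv\tau=\iint\beta_R'(s)H(\tau,u)\,\dv s\,\dv\tau\le\lVert H\rVert.
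  \end{equation}

  The space $\M_0$ consists of the constant pair alone, and this solution is regular. Next, $\M_R$ is empty for large $R$. Indeed, given a solution with $R\ge1$, \eqref{eq:energy} provides $s\in[-R,R]$ with $\int_0^1\abs{\partial_\tau u-V_H}^2\,\dv\tau\le\lVert H\rVert/2R$. If solutions existed for arbitrarily large $R$, a subsequence of these paths would converge uniformly to a trajectory of $V_H$ with both ends on $\iota(L)$, contrary to the choice of $H$.

  Fix $R_0$ with $\M_{R_0}=\emptyset$. The space $\bigcup_{0\le R\le R_0}\set{R}\times\M_R$ cannot be compact. Otherwise, a small perturbation of the section, supported near this space and away from $R=0$ and $R=R_0$, would have as its zero set a compact $1$-manifold with exactly one boundary point.

  So there is a sequence of solutions $(R_i,u_i,\ell_i)$, with $R_i\le R_0$, having no convergent subsequence. Give $\Db$ the Euclidean metric and $L$ the metric pulled back by $\iota$, and let $c_i=\max\abs{\dv u_i}$, attained at $\zeta_i\in\Db$. Each $\ell_i$ is then $c_i$-Lipschitz. If a subsequence of the $c_i$ were bounded, elliptic regularity would produce a convergent subsequence of solutions. Hence $c_i\to\infty$.

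  Now rescale the domain about $\zeta_i$ by the factor $c_i$. The Hamiltonian term in \eqref{eq:floer} is uniformly bounded on $\Db$, so it disappears in the limit, and the norms $\lVert\dv u_i\rVert_{L^2}$ are bounded by \eqref{eq:energy}. A subsequence thus converges in $C^1_{\mathrm{loc}}$ to a non-constant holomorphic map $v$ of finite area, with values in $K$, defined on $\C$ or on $\Hb$. The first possibility is excluded by Liouville's theorem. In the second, the rescaled lifts are uniformly Lipschitz, so a subsequence converges to a continuous lift $\ell\colon\R\to L$ of $v|_\R$. Then $(v,\ell)$ is a teardrop.
\end{proof}

\subsection{Hyperbolic actions}\label{subsec:actions}
From now until the end of \S\ref{sec:criterion}, we let $\C^*$ act on $\C\times\C^M$ by
\[
  \sigma\cdot(y,\xi_1,\dots,\xi_M)=(\sigma^{-N}y,\sigma^{w_1}\xi_1,\dots,\sigma^{w_M}\xi_M),
\]
where $N,w_1,\dots,w_M$ are positive integers, and we fix an invariant closed complex submanifold $X\subset\C\times\C^M$. The action need not be effective. We single out one of the coordinates $\xi_i$, call it $z$, and call its weight $w$. Set
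\[
  D=X\cap\set{y=0},\qquad F=X\cap\set{y=1}.
\]
We regard the \defword{slice} $F$ as a submanifold of $\C^M$; it is smooth because the orbits are transverse to it.

The map
\[
  p\colon F\times\C^*\to X\setminus D,\qquad p(q,\sigma)=\sigma\cdot q,
\]
is an $N$-sheeted holomorphic covering: a preimage of a point amounts to a solution $\sigma$ of $\sigma^{-N}=y$. We will use two functions on $X$,
\[
  h=z^Ny^w\qquad\text{and}\qquad\Phi_0=\abs{y}^2+\sum_i\abs{y}^{2w_i/N}\abs{\xi_i}^2.
\]
They satisfy
\begin{equation}\label{eq:pullbacks}
  h(p(q,\sigma))=z(q)^N,\qquad\Phi_0(p(q,\sigma))=\abs{\sigma}^{-2N}+\abs{q}^2.
\end{equation}
Hence $\Phi_0$ is smooth and strictly plurisubharmonic on $X\setminus D$, and $p^*\omega_{\Phi_0}$ is a product form. However, $\Phi_0$ is in general only continuous along $D$, where it vanishes, and so we have to modify it. Compare \cite[Proposition~2.4]{ABP}.

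\begin{lem}\label{lem:potential}
  For each compact $K\subset X\setminus D$, there is a complete potential $\Phi$ on $X$ which equals $\Phi_0$ near $K$.
\end{lem}
\begin{proof}
  Choose $c>0$ with $\Phi_0\ge4c$ on $K$. Let $\rho=c+\varepsilon(\abs{y}^2+\abs{\xi}^2)$, with $\varepsilon>0$ so small that $\rho<2c$ on $K$.

  Let $\Phi_1$ be a regularized maximum of $\Phi_0$ and $\rho$ \cite[Lemma~I.5.18]{Dem}. This function is at least $\max(\Phi_0,\rho)$, equals it wherever $\abs{\Phi_0-\rho}\ge c/2$, and is smooth and strictly plurisubharmonic wherever both $\Phi_0$ and $\rho$ are. Thus $\Phi_1=\Phi_0$ near $K$, and $\Phi_1=\rho$ on the neighbourhood $\set{\Phi_0<c/2}$ of $D$. It is exhausting since $\Phi_1\ge\rho$. Finally, we make it complete as in \S\ref{subsec:stein}.
\end{proof}

\section{Proving the criterion}\label{sec:criterion}
\subsection{Narrow Lagrangians}
We work in $(F\times\C^*,p^*\omega_{\Phi_0})$, where our Lagrangians will be embedded.

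\begin{defn}\label{defn:narrow}
  A closed embedded Lagrangian $L\subset F\times\C^*$ is \defword{narrow} if:
  \begin{enumerate}[(i)]
  \item\label{item:angle} the function $(q,\sigma)\mapsto z(q)$ is nowhere zero on $L$, and has a continuous argument $\theta\colon L\to\R$ with $\max\theta-\min\theta<2\pi w/N$;
  \item\label{item:exact} the form $p^*(\lambda_{\Phi_0}-2\,\dv\arg y)$ is exact on $L$.
  \end{enumerate}
\end{defn}

\begin{rmk}\label{rmk:narrow}
  Narrowness is preserved by small Hamiltonian isotopies of $F\times\C^*$. Indeed, \ref{item:angle} is an open condition, and the form in \ref{item:exact} is a primitive of the symplectic form.
\end{rmk}

\begin{propn}\label{propn:no-teardrops}
  Let $L$ be narrow, and let $\Phi$ be a potential on $X$ which equals $\Phi_0$ near $p(L)$. Then there is no teardrop on the Lagrangian immersion $\iota=p|_L\colon L\to(X,\omega_\Phi)$.
\end{propn}
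\begin{proof}
  Suppose $(v,\ell)$ is a teardrop. Write $\Hb_r=\Hb\cap\set{\abs{\zeta}\le r}$, and let $C_r$ be the semicircular part of its boundary. By the Cauchy--Schwarz inequality,
  \[
    \int_1^\infty\operatorname{length}(v|_{C_r})^2\,\frac{\dv r}{r}\le\pi\int_\Hb v^*\omega_\Phi<\infty.
  \]
  Hence there are radii $r_i\to\infty$ for which the lengths of the arcs $v|_{C_{r_i}}$ tend to zero. These arcs have their endpoints on the compact set $\iota(L)$, on which neither $h$ nor $y$ vanishes.

  We first show that $v$ avoids $D$. By \eqref{eq:pullbacks}, $N\theta\circ\ell$ is a continuous argument of $h\circ v$ along $\R$. The change in the argument of $h\circ v$ along $C_{r_i}$ tends to zero. The total change around $\partial\Hb_{r_i}$ is therefore at most
  \[
    N(\max\theta-\min\theta)+o(1),
  \]
  which by \ref{item:angle} is less than $2\pi w$ for large $i$. So $h\circ v$ has fewer than $w$ zeros in $\Hb_{r_i}$, counted with multiplicity. But $h=z^Ny^w$, so a zero of $y\circ v$ would be a zero of $h\circ v$ of order at least $w$. Since the $\Hb_{r_i}$ exhaust $\Hb$, we conclude that $y\circ v$ has no zeros.

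  It follows that $v$ lifts to a map $\tilde v\colon\Hb\to F\times\C^*$ with $\tilde v(0)=\ell(0)$. By uniqueness of path lifting, $\tilde v|_\R=\ell$. The points $\ell(r_i)$ and $\ell(-r_i)$ are thus joined by the arc $\tilde v|_{C_{r_i}}$, whose length in the pulled-back metric tends to zero.

  Now $\lambda'=\lambda_\Phi-2\,\dv\arg y$ is a primitive of $\omega_\Phi$ on $X\setminus D$, and by \ref{item:exact} we have $\iota^*\lambda'=\dv\Gamma$ for a function $\Gamma$ on $L$. Stokes' theorem gives
  \[
    \int_{\Hb_{r_i}}v^*\omega_\Phi=\Gamma(\ell(r_i))-\Gamma(\ell(-r_i))+\int_{C_{r_i}}v^*\lambda'.
  \]
  The last term tends to zero, since $\lambda'$ is bounded near $\iota(L)$. So does the difference before it, since $L$ is compact and \emph{embedded} in $F\times\C^*$. Hence $v$ has area zero and is constant, a contradiction.
\end{proof}

\subsection{The criterion}
We can now reduce the problem to one about the slice.

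\begin{thm}\label{thm:criterion}
  In the situation of \S\ref{subsec:actions}, suppose that $F$ contains a closed embedded exact Lagrangian $S$ on which $z$ is nowhere zero and has a continuous argument of oscillation less than $2\pi w/N$. Then, for some complete potential on $X$, the map
  \[
    S\times S^1\to X,\qquad(q,\sigma)\mapsto\sigma\cdot q,
  \]
  is a Lagrangian immersion whose image is not displaceable. Consequently, $X$ is not symplectomorphic to a standard symplectic vector space, and is not biholomorphic to any product $Y\times\C$.
\end{thm}
\begin{proof}
  Let $L=S\times\set{\abs{\sigma}=1}$. By \eqref{eq:pullbacks}, we have
  \[
    p^*\lambda_{\Phi_0}=\lambda_F+p^*(2\abs{y}^2\,\dv\arg y),
  \]
  where $\lambda_F$ is the Liouville form of $F\subset\C^M$. Since $\abs{y}=1$ on $p(L)$ and $\lambda_F|_S$ is exact, $L$ is Lagrangian and satisfies condition~\ref{item:exact} of Definition~\ref{defn:narrow}. Condition~\ref{item:angle} holds by hypothesis.

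  Take $\Phi$ as in Lemma~\ref{lem:potential}, with $K=p(L)$. By Propositions~\ref{propn:no-teardrops} and~\ref{propn:gromov}, $p(L)$ is not displaceable. The remaining claims follow from Lemma~\ref{lem:split} and the fact that compact subsets of a symplectic vector space are displaceable.
\end{proof}

\subsection{Relationship to immersed Floer cohomology}\label{subsec:floer}
The proof of Theorem~\ref{thm:criterion} made no use of Floer cohomology. But the conjecture in \cite{ABP} is phrased in those terms, so we explain why the Floer cohomology is non-zero as well. The reasoning is the familiar one for immersions bounding no discs with few corners; compare \cite{AB}.

Suppose that $S$ is stably parallelizable, so that $L=S\times S^1$ is spin. After a generic small Hamiltonian isotopy of $L$ in $F\times\C^*$, the immersion $\iota=p|_L$ has only transverse double points, and $L$ is still narrow by Remark~\ref{rmk:narrow}. Choose $\Phi$ by Lemma~\ref{lem:potential} for this $L$.

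Recall from \cite{AJ} that the Floer complex of $\iota$ is the sum of the cochains on $L$ and a module generated by the ordered double points, with coefficients in a Novikov field $\Lambda$. The terms of positive energy in the operations $\mathfrak m_0$ and $\mathfrak m_1$ are virtual counts of stable holomorphic discs. A marked point of such a disc is a corner exactly when the corresponding input or output is a double point.

\begin{propn}\label{propn:floer}
  For the integrable complex structure, we have $\mathfrak m_0=0$, and the Floer cohomology of $\iota$ with zero bounding cochain contains $H^*(L;\Lambda)$ as a direct summand.
\end{propn}
\begin{proof}
  We claim that a stable disc is constant if at most one of its marked points is a corner. There are no non-constant sphere components, as $X$ is Stein. Root the tree of disc components at the one carrying the corner, or anywhere if there is none. If some component is non-constant, choose such a component as far from the root as possible.

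  All components beyond the chosen one are constant, and a constant disc has an even number of corners. Working inwards from the leaves, we find that none of the nodes beyond the chosen component is a corner. That component therefore has at most one corner, contradicting Proposition~\ref{propn:no-teardrops}.

  So the moduli spaces defining $\mathfrak m_0$ are empty. The same is true of those defining the positive-energy terms of $\mathfrak m_1$ with input or output a cochain on $L$. Thus the cochains on $L$, with their ordinary differential, split off from the Floer complex.
\end{proof}

\section{Exotic Stein structures}\label{sec:exotic}
We now apply Theorem~\ref{thm:criterion} to the hypersurfaces \eqref{eq:family}. We compute the weights, and then construct a Lagrangian in the slice on which the argument of $z$ varies by hardly more than $2\pi/a$.

\subsection{The hypersurfaces and their weights}
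After multiplying the coordinates by suitable roots of unity, we may write \eqref{eq:family} as
\begin{equation}\label{eq:normal}
  X=\Big\{y^m(x^d+z^a)^l+\sum_jt_j^{b_j}-x=0\Big\}.
\end{equation}

\begin{lem}
  The hypersurface $X$ is smooth.
\end{lem}
\begin{proof}
  Put $f=x^d+z^a$, and suppose that all partial derivatives of the equation vanish at a point of $X$. The $x$-derivative gives $dl\,y^mf^{l-1}x^{d-1}=1$, so $y\ne0$. The $y$-derivative then gives $f=0$. Hence $l=1$, so $d\ge2$ and $x\ne0$. But the $t_j$-derivatives give $t_j=0$ for all $j$, and now \eqref{eq:normal} says that $x=0$.
\end{proof}

Let $B=b_1\cdots b_k$. Equation \eqref{eq:normal} is homogeneous of weight $maB$ if we give $x$, $z$, $t_j$ and $y$ the respective weights
\[
  maB,\qquad w=mdB,\qquad maB/b_j,\qquad -N=-(dl-1)aB.
\]
We are thus in the situation of \S\ref{subsec:actions}, and
\begin{equation}\label{eq:ratio}
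  \frac wN=\frac1a\cdot\frac{md}{dl-1}.
\end{equation}
This exceeds $1/a$ if and only if $m\ge l$.

The slice is $F=\set{G=0}\subset\C^{k+2}$, where
\[
  G(x,z,t)=(x^d+z^a)^l+\sum_jt_j^{b_j}-x.
\]
We note that $\dv G\ne0$ along $F$. At a critical point we would have $t=0$ and $f^{l-1}\ne0$, hence $z=0$, and then $x$ would be a multiple root of $x^{dl}-x$. This polynomial has only simple roots.

\subsection{A Lagrangian in the slice}
The Lagrangian constructed below is in essence a matching cycle for the function $z$, in the sense of \cite{Sei}. Since the critical points of $z$ may be degenerate, it is simpler to obtain it as the real locus of a nearby equation.

\begin{propn}\label{propn:sphere}
  For each $\varepsilon>0$, there is a closed, embedded, stably parallelizable exact Lagrangian $S\subset F$ on which $z$ is nowhere zero and has a continuous argument of oscillation less than $2\pi/a+\varepsilon$.
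\end{propn}
\begin{proof}
  For each integer $e\ge2$, fix a smooth properly embedded curve $\gamma_e\cong\R$ in $\C\setminus\set{0}$, closed as a subset of $\C$, with the following properties. It lies in the sector $0\le\arg\zeta\le2\pi/e$, it meets the open unit disc, and outside that disc it coincides with the two boundary rays of the sector.

  The function $\abs{\zeta}^e-\zeta^e$ on $\gamma_e$ is smooth and compactly supported. Extend it to a compactly supported smooth function $\chi_e\colon\C\to\C$, and for small $\delta>0$ put $\chi_e^\delta(\zeta)=\delta^e\chi_e(\zeta/\delta)$. Then
  \begin{equation}\label{eq:chi}
    \zeta^e+\chi_e^\delta(\zeta)=\abs{\zeta}^e\ \text{ on }\delta\gamma_e,\qquad
    \chi_e^\delta=O(\delta^2),\qquad\dv\chi_e^\delta=O(\delta).
  \end{equation}
  For $s\in[0,1]$, define
  \[
    G_s=\big(x^d+z^a+s\chi_a^\delta(z)\big)^l+\sum_j\big(t_j^{b_j}+s\chi_{b_j}^\delta(t_j)\big)-x,
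    \qquad F_s=\set{G_s=0}.
  \]
  Thus $F_0=F$. We will find an isotropic submanifold of $F_1$ and carry it to $F_0$.

  The product of curves
  \[
    \Pi=\R\times\delta\gamma_a\times\delta\gamma_{b_1}\times\dots\times\delta\gamma_{b_k}\subset\C^{k+2}
  \]
  is a Lagrangian diffeomorphic to $\R^{k+2}$. The standard Liouville form $\lambda$ is therefore exact on it. By \eqref{eq:chi}, $G_1$ is real on $\Pi$:
  \[
    G_1|_\Pi=(x^d+\abs{z}^a)^l+\sum_j\abs{t_j}^{b_j}-x.
  \]
  Let $S_1=\Pi\cap\set{G_1=0}\cap\set{x\ge0}$. We claim that, for small $\delta$, this is a closed hypersurface in $\Pi$.

  First, $G_1>0$ on $\Pi\cap\set{x=0}$, since $z\ne0$ on $\Pi$. Next, $G_1<0$ at the points of $\Pi$ with $x=1/2$ and $\abs{z},\abs{t_j}\le\delta$, so $S_1$ is non-empty. On $S_1$ we have $x\ge x^{dl}$, so $x\le1$, and hence also $\abs{z},\abs{t_j}\le1$. Thus $S_1$ is compact.

  It remains to see that $S_1$ is cut out transversely. If one of $\abs{z},\abs{t_1},\dots,\abs{t_k}$ exceeds $\delta$, then the corresponding curve is locally a ray, and $G_1$ has positive derivative along it. Otherwise, $G_1=x^{dl}-x+O(\delta^2)$ and $\partial_xG_1=dl\,x^{dl-1}-1+O(\delta^2)$, and these cannot both vanish when $\delta$ is small. This proves the claim.

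  In particular, $S_1\subset F_1$ has dimension $k+1$, is stably parallelizable, and $\lambda|_{S_1}$ is exact. Moreover, on $S_1$ we have
  \begin{equation}\label{eq:sector}
    \abs{z}\ge c\delta\qquad\text{and}\qquad0\le\arg z\le2\pi/a,
  \end{equation}
  where $c>0$ is the distance from $\gamma_a$ to the origin.

  We now apply symplectic parallel transport inside the ball $U$ of radius $k+3$ about the origin. By \eqref{eq:chi}, we have $G_s-G=O(\delta^2)$, $\partial_sG_s=O(\delta^2)$ and $\dv G_s-\dv G=O(\delta)$ on $\overline U$, uniformly in $s$. Recall that $\dv G$ is complex linear and non-zero along $F$. For small $\delta$, each $F_s\cap U$ is therefore a symplectic submanifold, and $\dv G_s$ restricts to an isomorphism on its symplectic normal bundle, with inverse bounded independently of $s$ and $\delta$.

  Let $V_s$ be the section of this normal bundle with $\dv G_s(V_s)=-\partial_sG_s$. Then $\abs{V_s}=O(\delta^2)$. Integrating $V_s$ from $s=1$ to $s=0$ gives embeddings $\psi_s\colon S_1\to F_s\cap U$, where $\psi_1$ is the inclusion, which move points by $O(\delta^2)$. Since $V_s$ is symplectically orthogonal to $F_s$, Cartan's formula gives
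  \[
    \frac{\dv}{\dv s}\psi_s^*\lambda=\dv\big(\lambda(V_s)\circ\psi_s\big).
  \]
  Hence $\psi_0^*\lambda$ is exact. As $F$ has complex dimension $k+1$, the submanifold $S=\psi_0(S_1)$ is an exact Lagrangian in $F$.

  Finally, $z$ has changed by $O(\delta^2)$. By \eqref{eq:sector}, it remains non-zero and its argument has changed by $O(\delta)$. So $S$ is as required once $\delta$ is small enough.
\end{proof}

\subsection{Exotic $\C^n$}
\begin{thm}\label{thm:exotic}
  Let $X$ be the hypersurface \eqref{eq:family}, with $m\ge l$. For a suitable complete potential, $X$ contains a closed immersed Lagrangian which has non-zero Floer cohomology and is not displaceable. Hence $X$ is not symplectomorphic to the standard $\R^{2k+4}$, and is not biholomorphic to $Y\times\C$ for any $Y$. In particular, it is not biholomorphic to $\C^{k+2}$.
\end{thm}
\begin{proof}
  By \eqref{eq:ratio}, we can choose $\varepsilon>0$ with $2\pi/a+\varepsilon<2\pi w/N$. The Lagrangian $S$ of Proposition~\ref{propn:sphere} then satisfies the hypothesis of Theorem~\ref{thm:criterion}, which gives the last two sentences. For the first, use the perturbation of $S\times S^1$ from \S\ref{subsec:floer}. Its Floer cohomology is non-zero by Proposition~\ref{propn:floer}, and its image is not displaceable by Propositions~\ref{propn:gromov} and~\ref{propn:no-teardrops}.
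\end{proof}

\begin{cor}\label{cor:conj}
  The conclusions of Theorem~\ref{thm:exotic} hold for $H'$ and for $M'$.
\end{cor}
\begin{proof}
  The threefold $H'$ is the case $m=l=k=1$, $d=2$, $a=3$, $b_1=2$ of \eqref{eq:family}. The substitution $u=t_2+it_3$, $v=-t_2+it_3$ turns $-uv$ into $t_2^2+t_3^2$. It thus identifies $M'$ with the case $m=l=1$, $k=3$, $d=2$, $a=3$, $b_1=b_2=b_3=2$.
\end{proof}

\begin{rmk}\label{rmk:borderline}
  When $m<l$, the ratio \eqref{eq:ratio} is at most $1/a$, and our argument gives nothing. This range includes the Koras--Russell threefolds of the first kind, and those of the second kind with $l\ge2$. The Russell cubic is a borderline case. There $w/N=1/a$, and the invariant function $z^ay$ has a simple zero along $\set{y=0}$, so the winding number no longer rules out a teardrop.
\end{rmk}

\begin{thebibliography}{McL14}

\bibitem[Aka15]{Aka}
M.~Akaho, \emph{Symplectic displacement energy for exact Lagrangian immersions}, arXiv:1505.06560.

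\bibitem[AJ10]{AJ}
M.~Akaho and D.~Joyce, \emph{Immersed Lagrangian Floer theory}, J. Differential Geom. \textbf{86} (2010), 381--500.

\bibitem[AB18]{AB}
G.~Alston and E.~Bao, \emph{Exact, graded, immersed Lagrangians and Floer theory}, J. Symplectic Geom. \textbf{16} (2018), 357--438.

\bibitem[ABP26]{ABP}
D.~Auroux, S.~Bai and D.~Pomerleano, \emph{Exotic affine varieties and SYZ mirror symmetry}, arXiv:2612.18924.

\bibitem[CM19]{CM}
R.~Casals and E.~Murphy, \emph{Legendrian fronts for affine varieties}, Duke Math. J. \textbf{168} (2019), 225--323.

\bibitem[CE12]{CE}
K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem[Dem12]{Dem}
J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[EG91]{EG}
Y.~Eliashberg and M.~Gromov, \emph{Convex symplectic manifolds}, Proc. Sympos. Pure Math. 52, Part~2 (1991), 135--162.

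\bibitem[Gro85]{Gro}
M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[IS02]{IS}
S.~Ivashkovich and V.~Shevchishin, \emph{Reflection principle and $J$-complex curves with boundary on totally real immersions}, Commun. Contemp. Math. \textbf{4} (2002), 65--106.

\bibitem[KML97]{KML}
S.~Kaliman and L.~Makar-Limanov, \emph{On the Russell--Koras contractible threefolds}, J. Algebraic Geom. \textbf{6} (1997), 247--268.

\bibitem[KZ99]{KZ}
S.~Kaliman and M.~Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

\bibitem[KR97]{KR}
M.~Koras and P.~Russell, \emph{Contractible threefolds and $\C^*$-actions on $\C^3$}, J. Algebraic Geom. \textbf{6} (1997), 671--695.

\bibitem[MS12]{MS}
D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc. Colloq. Publ. 52, 2012.

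\bibitem[McL09]{McL09}
M.~McLean, \emph{Lefschetz fibrations and symplectic homology}, Geom. Topol. \textbf{13} (2009), 1877--1944.

\bibitem[McL14]{McL14}
M.~McLean, \emph{Symplectic invariance of uniruled affine varieties and log Kodaira dimension}, Duke Math. J. \textbf{163} (2014), 1929--1964.

\bibitem[Oh97]{Oh}
Y.-G.~Oh, \emph{Gromov--Floer theory and disjunction energy of compact Lagrangian embeddings}, Math. Res. Lett. \textbf{4} (1997), 895--905.

\bibitem[Sei08]{Sei}
P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Math. Soc., 2008.

\bibitem[SS05]{SS}
P.~Seidel and I.~Smith, \emph{The symplectic topology of Ramanujam's surface}, Comment. Math. Helv. \textbf{80} (2005), 859--881.

\end{thebibliography}
\end{document}
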